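# Boundary doubling for the Stokes, Navier–Stokes and Lamé systems, and optimal stability for unknown boundaries

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove a doubling inequality, and hence strong unique continuation, at the boundary for the stationary Stokes, Navier–Stokes and Lamé systems in every dimension. It holds on $C^{1,\alpha}$ boundaries under no-slip, traction and Robin conditions, and on $C^{1,1}$ boundaries under Navier slip. We deduce that one boundary measurement determines an obstacle in a viscous fluid, or a cavity in an elastic body, with logarithmic stability. The known rate in three dimensions was log-log, and we show that a logarithmic rate is optimal. We also obtain stability for a Robin coefficient without any pointwise lower bound on the velocity.

## 1. Introduction

### 1.1. Previous results

Badra, Caubet and Dardé [BCD] quantified the Fabre–Lebeau unique continuation theorem [FL] and applied it to the recovery of boundary coefficients. Their estimate for the coefficient holds only where the velocity is bounded away from zero. In Remark 1.5 they ask for a bound on the rate at which a solution can vanish at the boundary.

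The same bound is the missing step in the stability theory for unknown boundaries. The state of the art is as follows.

* **Interior points.** Quantitative strong unique continuation is known for Stokes [LUW] and for Lamé [KLW].
* **Scalar equations.** Boundary doubling is known for the Dirichlet condition on $C^{1,\mathrm{Dini}}$ domains [AE, KN], and for Neumann and Robin conditions on $C^{1,1}$ domains [AE, LW, Li]. It gives optimal logarithmic stability for unknown boundaries [ABRV, DR]. Cai, Zhu and Zhuge [CZZ] treat the Neumann problem on planar $C^{1,\alpha}$ domains and leave higher dimensions open.
* **Two dimensions.** Boundary strong unique continuation and doubling for the clamped plate were proved in [ARV, MRV1]. The method of [ARV] uses a conformal map and a $C^{6,\alpha}$ boundary. It gives logarithmic stability for cavities in plane elasticity [MRV2].
* **Three dimensions.** Only log-log stability is known, due to Morassi and Rosset [MR] for elastic cavities and to Ballerini [B1, B2] for obstacles in a fluid. The reason given in [B1] is that "no doubling inequalities at the boundary for systems are available". See also the introduction of [ARV].

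To my knowledge, boundary strong unique continuation for no-slip Stokes flow and for traction-free elasticity was open for $n\ge3$ even on $C^\infty$ boundaries.

### 1.2. The doubling theorem

Fix $n\ge2$, $0<\alpha\le1$, and $\kappa_*\ge0$ with $(n-2)\kappa_*<n$. Let $\Omega=\{x_n>\gamma(x')\}$, $\Gamma=\partial\Omega$ and $\Omega_r=\Omega\cap B_r$. Let $\kappa$ be a function on $\Omega$, and assume
$$\gamma(0)=0,\quad\nabla\gamma(0)=0,\quad[\nabla\gamma]_{C^\alpha}\le M,\qquad 0\le\kappa\le\kappa_*,\quad[\kappa]_{C^\alpha}\le M .$$
Write $e(u)$ for the symmetric gradient, and put
$$S=S(u,q)=2e(u)-(1-\kappa)qI,\qquad W=(\nabla u,q),\qquad U=(u,\nabla u,q).$$

We call $(u,q)\in H^1\times L^2(\Omega_R)$ an **$M$-solution** in $\Omega_R$ if
$$\operatorname{div}S=f,\qquad\operatorname{div}u+\kappa q=0,\qquad|f|\le M|U|,\tag{1.1}$$
and one of the following holds in the weak sense on $\Gamma\cap B_R$:

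* **(Dir)** $u=0$;
* **(Rob)** $|S\nu|\le M|u|$;
* **(Nav)** $u\cdot\nu=0$ and $|(S\nu)_{\rm tan}|\le M|u|$. In this case we assume $\alpha=1$.

Note that (1.1) implies
$$\Delta u-\nabla q=f,\qquad\Delta\big((1+\kappa)q\big)=-\operatorname{div}f.\tag{1.2}$$

The case $\kappa=0$ contains the Stokes system, the Oseen system with bounded coefficients, and bounded solutions of the stationary Navier–Stokes equations.

For the Lamé system take $\kappa=\mu/(\lambda+\mu)$ and $q=-\kappa^{-1}\operatorname{div}u$. The stress is then $\mu S$. This covers Lipschitz $\mu$ and $C^\alpha$ coefficients $\lambda$, with $\mu$ and $2\mu+n\lambda$ bounded below by a positive constant.

Define
$$E(r)=\|(u,rW)\|_{L^2(\Omega_r)},\qquad N(r)=\log_2\frac{E(2r)}{E(r)}.$$

**Theorem A.** *There are $r_0\in(0,1/8)$ and $C$, depending only on $n,\alpha,\kappa_*,M$, with the following property. For every $M$-solution in $\Omega_1$, either $U=0$ in $\Omega_{2r_0}$, or $E(r)>0$ for all $r>0$ and*
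$$N(r)\le C\,(1+N(R))\qquad\text{for }0<r\le R\le r_0 .$$

**Corollary B.** *Suppose in addition that $\kappa\ge1/M$, or that $\kappa\equiv0$ and $|f|\le M|(u,\nabla u)|$. If $u\not\equiv0$ in $\Omega_R$ and $0<r\le R\le r_0$, then*
$$\|u\|_{L^2(\Omega_{2r})}\le C\Big(\frac{E(2R)}{\|u\|_{L^2(\Omega_R)}}\Big)^{C}\|u\|_{L^2(\Omega_r)} .$$
*In particular, if $\|u\|_{L^2(\Omega_r)}=O(r^k)$ for every $k$, then $u=0$ in $\Omega_{r_0}$.*

There is also a scalar consequence. Suppose $|\Delta w|\le M|(w,\nabla w)|$ and $|\partial_\nu w|\le M|w|$. Then $u(x_0,x)=w(x)e_0$ and $q=\kappa=0$ satisfy (1.1) and (Rob) in $\mathbb R\times\Omega$. So doubling and strong unique continuation hold for the Neumann and Robin Laplacian on $C^{1,\alpha}$ domains in every dimension.

### 1.3. Vanishing on the boundary and the Robin coefficient

We take $r_0$ so small that Theorem A holds, with uniform constants, at every centre in $\Gamma\cap B_{r_0}$.

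**Theorem C.** *(a) Let $(u,q)$ be an $M$-solution in $\Omega_1$ with (Rob), and suppose $E(1)\le K$ and $E(r_0/2)\ge1/K$. Then*
$$\int_{\Gamma\cap B_{r_1}}|u|^{-s}\le C,$$
*where $s,r_1,C>0$ depend only on $n,\alpha,\kappa_*,M,K$.*

*(b) Let $\mathcal O\subset\mathbb R^n$, $n\le3$, be a bounded connected $C^2$ domain, and let $\Sigma,\Gamma_0\subset\partial\mathcal O$ be disjoint nonempty open sets. Let $(u_i,q_i)$, $i=1,2$, solve the unforced stationary Navier–Stokes equations with $S(u_i,q_i)\nu+a_iu_i=0$ on $\Gamma_0$. Assume*
$$\|u_i\|_{H^2}+\|q_i\|_{H^1}+\|a_i\|_{L^\infty}\le M,\qquad\|u_1\|_{L^2(\mathcal O)}\ge1/M .$$
*Suppose the Cauchy data $(u_i,S(u_i,q_i)\nu)$ differ by at most $\varepsilon<1/2$ in $H^{3/2}\times H^{1/2}(\Sigma)$. Then for every compact $\mathcal K\subset\Gamma_0$,*
$$\|a_1-a_2\|_{L^2(\mathcal K)}\le C|\log\varepsilon|^{-c},$$
*with $C,c>0$ depending only on $M$ and the sets involved.*

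This answers the question of [BCD, Remark 1.5] for the Robin condition. We make no claim about recovering the Navier friction coefficient.

### 1.4. Unknown boundaries

Let $\alpha<1$. Fix a bounded domain $\mathcal O$ with connected $C^{1,\alpha}$ boundary, and a nonempty open set $\Sigma\subset\partial\mathcal O$. A nonempty open set $D\subset\mathcal O$ is an **admissible obstacle** if:

* $\operatorname{dist}(D,\partial\mathcal O)\ge1/M$ and $\mathcal O\setminus\overline D$ is connected;
* in each ball of radius $1/M$ centred on $\partial D$, the set $\mathcal O\setminus\overline D$ coincides after a rigid motion with a domain $\Omega$ as in §1.2.

We consider two models in $\mathcal O\setminus\overline D$.

* **Fluid.** Here $\sigma=2e(u)-qI$, $\operatorname{div}\sigma=b\,(u\cdot\nabla)u$ and $\operatorname{div}u=0$, with a constant $b\in[0,M]$. On $\partial D$ we impose $u=0$.
* **Solid.** Here $\sigma=2\mu e(u)+\lambda(\operatorname{div}u)I$ and $\operatorname{div}\sigma=0$. On $\partial D$ we impose either $\sigma\nu=0$ or $u=0$. We assume $\|\mu\|_{C^{0,1}}+\|\lambda\|_{C^\alpha}\le M$ and $\min(\mu,2\mu+n\lambda)\ge1/M$ in $\mathcal O$.

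**Theorem D.** *Let $D_1,D_2$ be admissible obstacles, and let $(u_i,q_i)$ solve the same model in $\mathcal O_i=\mathcal O\setminus\overline{D_i}$. Assume*
$$\|U_i\|_{C^\alpha(\overline{\mathcal O_i})}\le M,\qquad\|e(u_i)\|_{L^2(\mathcal O_i)}\ge1/M,\tag{1.3}$$
$$\|u_1-u_2\|_{H^{1/2}(\Sigma)}+\|(\sigma_1-\sigma_2)\nu\|_{H^{-1/2}(\Sigma)}\le\varepsilon<1/2 .$$
*Then the Hausdorff distances satisfy*
$$d_H(\partial D_1,\partial D_2)+d_H(\overline{D_1},\overline{D_2})\le C|\log\varepsilon|^{-c},$$
*where $C,c>0$ depend only on $\mathcal O,\Sigma,\alpha,M$. Apart from the value of $c$, this modulus cannot be improved, even for the Stokes and constant-coefficient Lamé systems.*

The first bound in (1.3) is the regularity that Schauder theory provides for $C^{1,\alpha}$ boundary data. The second holds when the boundary data stay away from rigid motions.

### 1.5. Method

We separate two regimes.

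When $N(r)$ is large compared with a small power of $1/r$, we use a convexified logarithmic weight, as in [KSU], tilted slightly so that it increases into the domain. Weights transversal to the boundary are classical in boundary Carleman estimates; see [LR].

Our main observation is Lemma 4.2: for such a weight, a solution has negligible weighted mass within one wavelength of the boundary. We can therefore cut the solution off before it reaches the boundary and use only an interior estimate for the Euclidean Laplacian. Flattening is used only on very small balls, which is why $C^{1,\alpha}$ regularity suffices. The outcome is $N(r)\lesssim r^{-\beta}$ for every $\beta>0$.

At such low frequencies the boundary is flat enough that we can afford a half-space Carleman estimate with any fixed polynomial loss (Lemma 3.3). That estimate gives the uniform bound.

**Notation.** $\|\cdot\|$ is the $L^2$ norm, and a subscript indicates the set. Constants $C,c$ and exponents $A$ may change from line to line. They never depend on the solution or on the parameters $\tau,\eta,\delta$.

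## 2. The flat problem

Let $H=\{y_n>0\}$ and let $\kappa\in[0,\kappa_*]$ be constant. A field $v$ is *admissible* if $v=0$ on $\partial H$ in case (Dir), or $v_n=0$ on $\partial H$ in case (Nav). In case (Rob) every field is admissible.

We say that $(u,q)$ has **data** $(F,F_0,g)$ if $u$ is admissible and
$$\int_HS(u,q):\nabla v=\int_H(F:\nabla v+F_0\cdot v),\qquad\operatorname{div}u+\kappa q=g,\tag{2.1}$$
for all admissible $v\in H^1(H)$ of bounded support.

We use three classical tools (see [Ga] for the last two):

* Korn's inequality $\|\nabla v\|_H\le C\|e(v)\|_H$ for $\nabla v\in L^2(H)$;
* Nečas's inequality $\|q\|\le C(\|\nabla q\|_{H^{-1}}+\|q\|_{H^{-1}})$;
* solvability of $\operatorname{div}v=g$ with $v|_{\partial H}=0$ and $\|\nabla v\|\le C\|g\|$.

The condition $(n-2)\kappa_*<n$ gives, pointwise,
$$S:\nabla u\ge c|e(u)|^2-C|g||W|.\tag{2.2}$$
To see this for $\kappa\le1$, substitute $\operatorname{div}u=g-\kappa q$. For $\kappa>1$, eliminate $q$ and use $(\operatorname{div}u)^2\le n|e(u)|^2$.

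The following standard facts hold uniformly in $\kappa$.

**(H1) Solvability.** For $F,g\in L^2(H)$ there is a solution with data $(F,0,g)$ and $\|W\|\le C\|(F,g)\|$.

Indeed, reduce to $g=0$. Apply Lax–Milgram with $q=-\kappa^{-1}\operatorname{div}u$, or on solenoidal fields if $\kappa=0$. Bound $q$ by testing with a field of divergence $q$. The same proof works for measurable $\kappa\in[1/M,\kappa_*]$.

**(H2) Elliptic estimate.** If $\ell$ is linear, $|\nabla\ell|\le5$, and $(u,q)$ has bounded support, then
$$\|e^\ell U\|\le C\big(\|e^\ell(F,g,u)\|+\|e^\ell F_0\|_{(H^1)^*}+\|e^\ell q\|_{H^{-1}}\big).$$
To obtain this, test with $e^{2\ell}u$ and use (2.2). Then apply Korn's inequality to $e^\ell u$ and Nečas's inequality to $e^\ell q$.

**(H3) Regularity.** A solution with zero data in $B_1^+=B_1\cap H$ is smooth up to the flat boundary, and
$$|\nabla^jW(y)|\le C_j(1-|y|)^{-j-n/2}\|W\|_{B_1^+}.$$

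To flatten a curved boundary, put $\Phi(y)=(y',y_n+\gamma(y'))$ and $\tilde q=q\circ\Phi$. Put $\tilde u=u\circ\Phi$ in cases (Dir) and (Rob), and $\tilde u=(D\Phi)^{-1}u\circ\Phi$ in case (Nav).

**Lemma 2.1.** *Let $(u,q)$ be an $M$-solution. Let $0\le\chi\le1$ be a smooth cutoff supported in a ball $B_R$, $R\le4$, on whose upper half $(\tilde u,\tilde q)$ is defined. Then $(\chi\tilde u,\chi\tilde q)$ solves (2.1) with the constant $\kappa(0)$. The data are supported in $\operatorname{supp}\chi$ and satisfy*
$$|F|+|g|\le CM|y|^\alpha|\tilde W|+C(M+|\nabla\chi|)|\tilde u|,\qquad|F_0|\le C(M+|\nabla\chi|)|\tilde U|.\tag{2.3}$$
*The constant $C$ stays bounded as $M\to0$.*

*Proof.* Transform test fields in the same way as $u$. This preserves admissibility, and $\det D\Phi=1$. We have
$$|(\nabla v)\circ\Phi-\nabla\tilde v|\le CM(|y|^\alpha|\nabla\tilde v|+|\tilde v|),\qquad|\kappa\circ\Phi-\kappa(0)|\le CM|y|^\alpha .$$
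In case (Nav) this uses that $D\Phi$ is Lipschitz. The bound on $g$ follows.

Test the equation with the field whose transform is $\chi\tilde v$. Moving $\chi$ onto the solution costs at most $C\int|\nabla\chi|(|\tilde u||\nabla\tilde v|+|\tilde W||\tilde v|)$. The boundary term is at most
$$CM\int_{\partial H}|\chi\tilde u||\tilde v|\le CM\int_H\big(|\nabla(\chi\tilde u)||\tilde v|+|\chi\tilde u||\nabla\tilde v|\big).$$
So the left side of (2.1) is bounded by $\int_{\operatorname{supp}\chi}(m_1|\nabla\tilde v|+m_0|\tilde v|)$, where $m_1,m_0$ are the two right sides in (2.3). The Hahn–Banach theorem in $L^1$ gives $F$ and $F_0$. ∎

Finally, the problem is invariant under rigid motions. For $r\le1$, the pair $(u(rx),rq(rx))$ is an $Mr^\alpha$-solution, and its function $E$ at radius $s$ equals $r^{-n/2}E(rs)$.

## 3. Two half-space estimates

### 3.1. Linear weights

**Lemma 3.1.** *Let $\ell(y)=a\cdot y'+by_n$ with $|\nabla\ell|\le4$, and let $0<\delta\le\min(b,1)$. If $(u,q)$ and its data have bounded support, then for all $\tau>0$,*
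$$\|e^{\tau(\ell-\delta y_n)}(\tau u,W)\|\le C\delta^{-A}\|e^{\tau\ell}(F,\tau^{-1}F_0,g)\|.$$

*Proof.* By scaling we may take $\tau=1$. Apply (H2) with $\ell_0=\ell-\delta y_n$. The tangential frequencies $|\xi|>R$ contribute at most $CR^{-1}\|e^{\ell_0}U\|$ to $\|e^{\ell_0}u\|+\|e^{\ell_0}q\|_{H^{-1}}$. Fix $R$ so large that this contribution is absorbed. It remains to bound the part of $e^{\ell_0}(u,q)$ with $|\xi|\le R$.

*Reduction to an ODE.* Let a hat denote multiplication by $e^{a\cdot y'}$ followed by the Fourier transform in $y'$. Then $\nabla'$ becomes $i\zeta$, with $\zeta=\xi+ia$. Put $t=y_n$ and $Y(t)=(\hat u,(\hat S-\hat F)e_n)\in\mathbb C^{2n}$.

We have $\operatorname{div}(S-F)=-F_0$, and for $i<n$,
$$\partial_nu_i=S_{in}-\partial_iu_n,\qquad(1+\kappa)q=2g-S_{nn}-2\operatorname{div}'u',\qquad\partial_nu_n=g-\kappa q-\operatorname{div}'u'.$$
Therefore $|\hat q|\le C|(Y,\hat F,\hat g)|$, and
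$$Y'=\mathcal AY+G,\qquad\mathcal BY(0)=0,\qquad|\mathcal A|\le C,\quad|G|\le C|(\hat F,\hat F_0,\hat g)|.$$
Here $\mathcal B(u,T)$ is $u$, $T$ or $(u_n,T')$ in the cases (Dir), (Rob), (Nav). Also $Y$ vanishes for large $t$. By Plancherel's theorem it suffices to prove
$$\|e^{(b-\delta)t}Y\|\le C\delta^{-A}\|e^{bt}G\|\quad\text{in }L^2(0,\infty).\tag{3.1}$$

Let $k^2=\zeta\cdot\zeta$ with $\operatorname{Re}k\ge0$. Homogeneous solutions are biharmonic by (1.2), so $(\mathcal A^2-k^2)^2=0$.

*Case 1: $\operatorname{Re}k\le b-\delta/2$.* We have
$$Y(t)=-\int_t^\infty e^{(t-s)\mathcal A}G(s)\,ds,\qquad|e^{-s\mathcal A}|\le C(1+s)^{2n}e^{s\operatorname{Re}k}\quad(s\ge0).$$
Young's inequality gives (3.1). No boundary condition is needed.

*Case 2: $\operatorname{Re}k>b-\delta/2$.* Now $\delta/2\le|k|\le C$. The spectral projections for $\pm k$ are
$$\Pi_\pm=\tfrac12\pm\frac{3k^2\mathcal A-\mathcal A^3}{4k^3}.$$
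Since $(\mathcal A\mp k)^2\Pi_\pm=0$, we have $|e^{\mp s\mathcal A}\Pi_\pm|\le C\delta^{-3}(1+s)e^{-s\operatorname{Re}k}$ for $s\ge0$. Put $Y_\pm=\Pi_\pm Y$. Integrating from infinity gives
$$|Y_+(0)|+\|e^{bt}Y_+\|\le C\delta^{-A}\|e^{bt}G\|.$$

We claim that
$$|Z|\le C\delta^{-A}|\mathcal BZ|\qquad\text{for }Z=(u_0,T)\in\operatorname{ran}\Pi_-.\tag{3.2}$$
Such a $Z$ is the initial value of a decaying homogeneous solution. With $w=(i\zeta,-k)$, so that $w\cdot w=0$, these solutions are
$$q=q_0e^{w\cdot y},\qquad u=\Big(u_0-\frac{q_0y_n}{2k}w\Big)e^{w\cdot y},\qquad w\cdot u_0=-(\kappa+\tfrac12)q_0 .$$
Their traction is $T=-ku_0+\big(u_{0n}-\frac{q_0}{2k}\big)w+(\kappa-\frac12)q_0e_n$. Hence
$$w\cdot T=kq_0,\qquad T_n=\kappa q_0-2ku_{0n}.$$

In case (Dir), $u_0$ determines $q_0$. In case (Rob), the last two identities determine $q_0$ and $u_{0n}$. In case (Nav), they give $(1+\kappa)kq_0=i\zeta\cdot T'+2k^2u_{0n}$. In the last two cases the formula for $T'$ then determines $u_0'$. We have divided only by $k$, $1+\kappa$ and $\kappa+\frac12$, so (3.2) holds.

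Since $\mathcal BY_-(0)=-\mathcal BY_+(0)$, we obtain $|Y_-(0)|\le C\delta^{-A}\|e^{bt}G\|$. Integrate the equation for $Y_-$ forward from $0$. As $\operatorname{Re}k-(b-\delta)\ge\delta/2$, Young's inequality gives (3.1). ∎

### 3.2. Power weights

**Lemma 3.2.** *Suppose $(u,q)$ has zero data in $B_1^+$. Then $W=\sum_{k\ge0}W_k$ in $B_1^+$, where $W_k=(\nabla u_{k+1},q_k)$ is a homogeneous polynomial of degree $k$. Each pair $(u_{k+1},q_k)$ has zero data in $H$, and*
$$|W_k(y)|\le C(1+k)^A|y|^k\|W\|_{B_1^+}.$$

*Proof.* Normalize $\|W\|_{B_1^+}=1$, and subtract an admissible constant so that $\|u\|_{B_1^+}\le C$.

Call a harmonic function on the full ball $B_1$ *tempered* if it is bounded by $C(1-|y|)^{-A}$. Equivalently, its homogeneous term of degree $k$ is bounded by $C(1+k)^A$ on the unit sphere, with other values of $C$ and $A$. Derivatives of tempered functions are tempered. We need two more properties.

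(i) *Every tempered function is $\partial_n$ of a tempered function.* Use the inner product $\langle P,Q\rangle_*=P(\partial)Q(0)$ on polynomials. Let $\mathcal H_k$ be the space of homogeneous harmonic polynomials of degree $k\ge1$. The adjoint of $\partial_n:\mathcal H_{k+1}\to\mathcal H_k$ is
$$P\mapsto P^*=y_nP-\frac{|y|^2\partial_nP}{n+2k-2}.$$
It satisfies
$$\|P^*\|_*^2=\langle P^*,y_nP\rangle_*=\|P\|_*^2+\Big(1-\frac2{n+2k-2}\Big)\|\partial_nP\|_*^2\ge\|P\|_*^2 .$$
So $\partial_n$ has a right inverse of norm at most one. On $\mathcal H_k$, $\|P\|_*^2$ equals $n(n+2)\cdots(n+2k-2)$ times the spherical mean of $P^2$ [ABR, Theorem 5.14]. Thus the right inverse is also a contraction in $L^2(\mathbb S^{n-1})$. Apply it term by term.

(ii) *Let $v$ be harmonic in $B_1^+$, smooth up to the flat boundary, and bounded by $C(1-|y|)^{-A}$. If $v$ or $\partial_nv$ agrees on $\{y_n=0\}$ with a tempered function, then $v$ extends to a tempered function.* Indeed, subtract that function, or its primitive from (i), and reflect.

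By (H3), all functions below obey the growth bound in (ii). We first show that the harmonic function $q$ is tempered.

* **(Dir).** The function $h=u_n-y_nq/2$ is harmonic and vanishes on $\{y_n=0\}$. There, $\partial_nh=-(\kappa+\frac12)q$. Apply (ii) to $h$ and then to $q$.
* **(Rob).** The function $h=S_{nn}-y_n\partial_nq$ is harmonic and vanishes on $\{y_n=0\}$. There, $\partial_nS_{nn}=-\sum_{i<n}\partial_iS_{in}=0$, so $\partial_nh=-\partial_nq$. Again apply (ii) twice.
* **(Nav).** On $\{y_n=0\}$ we have $u_n=0$ and $\partial_nu'=0$. Hence $\partial_nq=\partial_n^2u_n=-\kappa\partial_nq$, so $\partial_nq=0$.

Choose a tempered $Q$ with $\partial_nQ=q$. The field $v=u-\frac12y_n\nabla Q$ is harmonic. On $\{y_n=0\}$ it satisfies:

* $v=0$ in case (Dir);
* $\partial_nv_n=-\kappa q/2$ in case (Rob), and $v_n=0$ in case (Nav);
* $\partial_nv_i=-\partial_iv_n-\frac12\partial_iQ$ for $i<n$, in both of the last two cases.

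By (ii), $v$ is tempered. Expanding $u=v+\frac12y_n\nabla Q$ and $q$ gives the bound. The equations and boundary conditions are homogeneous, so they hold degree by degree. ∎

The next proof uses the device of subtracting Taylor polynomials, as in [JK].

**Lemma 3.3.** *Let $\tau=m+\frac{n+1}2$ with $m\ge1$ an integer. If $(u,q)$ and its data are compactly supported in $\overline H\setminus\{0\}$, then*
$$\big\||y|^{-\tau}(|y|^{-1}u,W)\big\|\le C\tau^A\big\||y|^{-\tau}(F,|y|F_0,g)\big\|.$$

*Proof.* The radial Hardy inequality gives $\||y|^{-\tau-1}u\|\le\||y|^{-\tau}\nabla u\|$, so it suffices to estimate $W$. It also gives $\||y|^{\tau-1}v\|\le\||y|^\tau\nabla v\|$ for test fields. By the Riesz representation theorem we may therefore assume $F_0=0$, with $|y|^{-\tau}F\in L^2$ but $F$ no longer compactly supported.

For $j\in\mathbb Z$ put
$$\mathcal S_j=H\cap\{e^{j/\tau}\le|y|<e^{(j+1)/\tau}\},\qquad a_j=\||y|^{-\tau}(F,g)\|_{\mathcal S_j}.$$
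By (H1), the data $1_{\mathcal S_0}(F,0,g)$ admit a solution with $\|W^0\|\le Ca_0$. Lemma 3.2 applies to it in $B_1^+$. Then $V^0=W^0-\sum_{k\le m}W^0_k$ comes from a solution with the same data, and
$$|V^0|\le C\tau^Aa_0|y|^{m+1}\quad\text{for }|y|\le e^{-1/\tau},\qquad|V^0|\le|W^0|+C\tau^Aa_0|y|^m\quad\text{for }|y|\ge e^{-1/\tau}.$$
Since $\tau-\frac n2=m+\frac12$, this gives $\||y|^{-\tau}V^0\|_{\mathcal S_i}\le C\tau^Ae^{-|i|/(2\tau)}a_0$.

By dilation we obtain $V^j$ with data $1_{\mathcal S_j}(F,0,g)$ and
$$\||y|^{-\tau}V^j\|_{\mathcal S_i}\le C\tau^Ae^{-|i-j|/(2\tau)}a_j .$$
By Young's inequality on $\mathbb Z$, the sum $V=\sum_jV^j$ converges in the weighted space, and $\||y|^{-\tau}V\|\le C\tau^{A+1}\|(a_j)\|_{\ell^2}$.

The difference $W-V$ comes from a solution with zero data in $H$, and $\|W-V\|_{B_R^+}=O(R^\tau)$ for $0<R<\infty$. By Lemma 3.2 at scale $R$, its term of degree $k$ is $O(R^{m+1/2-k})$ on the unit sphere. Letting $R\to0$ or $R\to\infty$ shows that every term vanishes. Hence $W=V$. ∎

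## 4. An almost sharp three-ball inequality

In this section, up to Corollary 4.4, constants depend only on $n,\alpha,\kappa_*$. Let $0<\eta\le\eta_0$ with $\eta_0$ small, and put
$$\varphi(x)=-\log|x|+\eta\Big((\log|x|)^2+\frac{x_n}{|x|}\Big).$$

**Lemma 4.1.** *Let $\tau\ge\eta^{-2}$. Suppose $w,F,F_0\in L^2(\mathbb R^n)$ are supported in $\{\frac12\le|x|\le4\}$ and $\Delta w=\operatorname{div}F+\tau F_0$. Then*
$$\|e^{\tau\varphi}(\tau w,\nabla w)\|\le C(\tau/\eta)^{1/2}\|e^{\tau\varphi}(F,F_0)\|.$$

*Proof.* Work first on the cylinder $\mathbb R\times\mathbb S^{n-1}$, with coordinates $t=-\log|x|$, $\omega=x/|x|$ and Laplacian $\Delta_c$. There $\varphi=t+\eta(t^2+\omega_n)$. For $|t|\le2$,
$$\nabla\varphi=\partial_t+O(\eta),\qquad\nabla^2\varphi=\eta\,(2\,dt^2-\omega_n\,g_{\mathbb S^{n-1}}).$$
Write $P=e^{\tau\varphi}\Delta_ce^{-\tau\varphi}=P_s+P_a$ with $P_s=\Delta_c+\tau^2|\nabla\varphi|^2$. For $v$ supported in $|t|\le2$, integration by parts gives
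$$\begin{aligned}2\langle P_sv,P_av\rangle&=\int4\tau\nabla^2\varphi(\nabla v,\nabla v)+\big(4\tau^3\nabla^2\varphi(\nabla\varphi,\nabla\varphi)-\tau\Delta_c^2\varphi\big)v^2\\&\ge-4\eta\tau\|\nabla v\|^2+(8-C\eta)\eta\tau^3\|v\|^2 .\end{aligned}$$
Also $\|\nabla v\|^2\le(1+C\eta)\tau^2\|v\|^2+\|P_sv\|\|v\|$. Hence
$$\|Pv\|^2\ge\tfrac12\|P_sv\|^2+\eta\tau^3\|v\|^2\ge c\,\eta\tau\|(\tau v,\nabla v)\|^2 .$$
Now $|x|^{(n+2)/2}\Delta|x|^{-(n-2)/2}=\Delta_c-(n-2)^2/4$, and the constant is absorbed. So, with $L=e^{\tau\varphi}\Delta e^{-\tau\varphi}$ and Euclidean norms,
$$(\eta\tau)^{1/2}\|(\tau v,\nabla v)\|\le C\|Lv\|\qquad\text{for }v\in H^2\text{ supported in }\{\tfrac14\le|x|\le5\}.\tag{4.1}$$

Let $v=e^{\tau\varphi}w$ and $\mathcal D=\|e^{\tau\varphi}(F,F_0)\|$. Then $Lv=\operatorname{div}G+\tau G_0$ with $G=e^{\tau\varphi}F$ and $\|G_0\|\le C\mathcal D$. Solve $(\Delta-\tau^2)z=\operatorname{div}G$ in $\mathbb R^n$, so that $\|(\tau z,\nabla z)\|\le\mathcal D$.

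Let $\chi$ be a fixed cutoff, supported in the larger annulus and equal to one near the smaller. Then $\|L(v-\chi z)\|\le C\tau\mathcal D$. By elliptic regularity $v-\chi z\in H^2$, and (4.1) finishes the proof. ∎

Write $d(x)=\operatorname{dist}(x,\Gamma)$ and $U_\tau=(\tau u,W)$, and put
$$\mathcal K_s=\Omega\cap\{1-s<|x|<4-2\eta+s\},\qquad0\le s\le2\eta .$$

**Lemma 4.2 (boundary layer).** *There is $A_1\ge2$ such that every $\eta^2$-solution in $\Omega_4$ satisfies, for $\tau\ge\eta^{-A_1}$,*
$$\|e^{\tau\varphi}U_\tau\|_{\mathcal K_\eta\cap\{d\le3/\tau\}}\le\tau^{-2}\|e^{\tau\varphi}U_\tau\|_{\mathcal K_{2\eta}} .$$

*Proof.* Set
$$\theta=\frac\alpha{1+\alpha},\qquad\rho=\tau^{-1/(1+\alpha)},\qquad m=\lceil6/\theta\rceil,\qquad\delta=\frac\eta{5m}.$$
Then $\tau\rho^{1+\alpha}=1$ and $\rho^\alpha=(\tau\rho)^{-1}=\tau^{-\theta}$. For large $A_1$ we have $7m\rho\le\eta$. For $0\le j\le m$ put
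$$\varphi_j=\varphi-j\delta d,\qquad\mathcal K^j=\mathcal K_{2\eta-7j\rho},\qquad X_j=\|e^{\tau\varphi_j}U_\tau\|_{\mathcal K^j}.$$
We claim that
$$X_{j+1}\le C\eta^{-A}\tau^{-\theta}X_j\qquad(0\le j<m).\tag{4.2}$$

The region $d\ge\rho$ contributes at most $e^{-\tau\delta\rho}X_j\le\delta^{-1}\tau^{-\theta}X_j$ to $X_{j+1}$.

Cover the rest of $\mathcal K^{j+1}$ by balls $B(z,2\rho)$ that meet it and have $\rho$-separated centres $z\in\Gamma$. The sets $\Omega\cap B(z,5\rho)$ lie in $\mathcal K^j$ and have bounded overlap.

Fix such a $z$. We have $z_n=O(\eta^2)$, and the inner normal at $z$ is $\mathbf n=e_n+O(\eta^2)$. Therefore
$$\nabla\varphi(z)\cdot\mathbf n=\eta/|z|+O(\eta^2)\ge\eta/5=m\delta .$$
Move $z$ to the origin, rotate $\mathbf n$ to $e_n$, and flatten as in Section 2. For $|y|\le4\rho$ we have $d=y_n+O(\rho^{1+\alpha})$. Since $\tau\rho^{1+\alpha}=1$, it follows that
$$\tau\varphi_j=\tau\varphi(z)+\tau\ell(y)+O(1),\qquad\tau\varphi_{j+1}=\tau\varphi(z)+\tau(\ell(y)-\delta y_n)+O(1).$$
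Here $\ell$ is linear, $|\nabla\ell|\le4$, and $\partial_n\ell\ge(m-j)\delta\ge\delta$.

Take $\chi$ supported in $B_{4\rho}$, equal to one on $B_{3\rho}$, with $|\nabla\chi|\le C/\rho$. By Lemma 2.1, the data of $(\chi\tilde u,\chi\tilde q)$ satisfy
$$|(F,\tau^{-1}F_0,g)|\le C\big(\rho^\alpha+(\tau\rho)^{-1}\big)|\tilde U_\tau|\le C\tau^{-\theta}|\tilde U_\tau|.$$
Lemma 3.1 now gives
$$\|e^{\tau\varphi_{j+1}}U_\tau\|_{\Omega\cap B(z,2\rho)}\le C\delta^{-A}\tau^{-\theta}\|e^{\tau\varphi_j}U_\tau\|_{\Omega\cap B(z,5\rho)}.$$
Squaring and summing over $z$ proves (4.2).

For large $A_1$ the factor in (4.2) is at most $\tau^{-\theta/2}$. Hence $X_m\le\tau^{-3}X_0$. Finally, $\mathcal K_\eta\subset\mathcal K^m$, and $\tau(\varphi-\varphi_m)\le1$ where $d\le3/\tau$. ∎

**Proposition 4.3.** *Every $\eta^2$-solution in $\Omega_4$ satisfies, for $\tau\ge\eta^{-A_1}$,*
$$E(2)\le e^{C\eta\tau}\big(2^\tau E(1)+2^{-\tau}E(4)\big).$$

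*Proof.* Let $\mathcal G=\mathcal K_0\cap\{d>3/\tau\}$. Choose $0\le\chi\le1$ in $C_c^\infty(\mathcal K_\eta)$, equal to one on $\mathcal G$, with $|\nabla^j\chi|\le C\tau^j$ for $j=1,2$.

Let $X$, $Y$, $Z$ be the norms of $e^{\tau\varphi}U_\tau$ on $\mathcal K_{2\eta}$, $\mathcal K_{2\eta}\setminus\mathcal G$ and $\mathcal K_{2\eta}\setminus\mathcal K_0$ respectively. By Lemma 4.2,
$$Y\le\tau^{-2}X+Z.$$

With $Q=(1+\kappa)q$, equations (1.2) give, in $\mathbb R^n$,
$$\begin{aligned}\Delta(\chi Q)&=\operatorname{div}(2Q\nabla\chi-\chi f)+f\cdot\nabla\chi-Q\Delta\chi,\\\Delta(\chi u)&=\nabla(\chi q)+\chi f-q\nabla\chi+2(\nabla u)\nabla\chi+u\Delta\chi .\end{aligned}$$
Apply Lemma 4.1 to both equations and use $|f|\le\eta^2|U_\tau|$. We get
$$\begin{aligned}\|e^{\tau\varphi}\chi q\|&\le C(\eta\tau)^{-1/2}(\eta^2X+\tau Y),\\\|e^{\tau\varphi}(\tau\chi u,\nabla(\chi u))\|&\le C(\tau/\eta)^{1/2}\big(\|e^{\tau\varphi}\chi q\|+\tau^{-1}\eta^2X+Y\big).\end{aligned}$$
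Combining these bounds,
$$X\le C\eta^{-1}(\eta^2X+\tau Y)\le C\big(\eta+(\eta\tau)^{-1}\big)X+C\tau\eta^{-1}Z .$$
For small $\eta_0$ this gives $X\le C\tau^2Z$.

On $\mathcal K_{2\eta}$ we have $\varphi=-\log|x|+O(\eta)$. Therefore
$$2^{-\tau}\|U\|_{\Omega_2\setminus\Omega_1}\le C\tau^3e^{C\eta\tau}\big(E(1)+4^{-\tau}E(4)\big).$$
Since $\eta\tau\ge\tau^{1/2}$, the factor $C\tau^3$ is at most $e^{C\eta\tau}$. Adding the norm on $\Omega_1$ proves the claim. ∎

We will also need the interior version, which is of a known type (compare [LUW, KLW]). Here $E$ is computed on full balls.

**Corollary 4.4.** *Suppose the equations in (1.1) hold in $B_{4r}$, with $r$ small in terms of $M$, with $\kappa\in[0,\kappa_*]$ measurable, and with $|f|\le M|U|+\psi$. Then for some fixed $\vartheta\in(0,1)$,*
$$E(2r)\le C\big(E(r)+\|\psi\|\big)^\vartheta\big(E(4r)+\|\psi\|\big)^{1-\vartheta}.$$

*Proof.* Rescale and repeat the last proof with a radial cutoff. Now $Y=Z$, so Lemma 4.2 is not needed. The source replaces $E(1)$ by $E(1)+\|\psi\|$. Fix $\eta$ with $e^{C\eta}\le\sqrt2$ and optimize in $\tau$. ∎

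## 5. Proof of Theorem A and Corollary B

Suppose $E(r)=0$ for some $r\le r_0$. Proposition 4.3, rescaled and with $\tau\to\infty$, gives $E(2r)=0$. This proves the dichotomy. From now on assume $E>0$.

**Step 1: low frequencies.** We show that there are $A_2$ and $C_1\ge1$ with the following property. Let $\tau-\frac{n+1}2\in\{2,3,\dots\}$ and $G(s)=s^{-\tau}E(s)$. Then
$$G(s)\le C_1^\tau\big(G(r)+G(\rho)\big)\qquad\text{for }0<r\le s\le\rho\le\tau^{-A_2}.\tag{5.1}$$

Flatten at the origin and define $\tilde E$ on half-balls. For small $s$ we have $\tilde E(s)\le CE(2s)$ and $E(s)\le C\tilde E(2s)$. Also, (5.1) is trivial when $s$ is comparable to $\rho$. So it suffices to prove it for $\tilde E$ and $s\le\rho/2$.

Take $\chi$ supported in $\{r/2\le|y|\le\rho\}$, equal to one on $\{r\le|y|\le\rho/2\}$, with $|\nabla\chi|\le C/|y|$. Put $\mathcal U=(|y|^{-1}\tilde u,\tilde W)$. By Lemma 2.1,
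$$|(F,|y|F_0,g)|\le C(\rho^\alpha+|y||\nabla\chi|)\,|\mathcal U|.$$
Apply Lemma 3.3 with parameter $\tau-1$. If $A_2$ is large, then $C\tau^A\rho^\alpha\le\frac12$, and the first term is absorbed. We obtain
$$\||y|^{1-\tau}\mathcal U\|_{\{r<|y|<\rho/2\}}\le C^\tau\big(r^{-\tau}\tilde E(r)+\rho^{-\tau}\tilde E(\rho)\big).$$
The left side plus $r^{-\tau}\tilde E(r)$ dominates $s^{-\tau}\tilde E(s)$. This proves (5.1).

**Step 2: high frequencies.** Suppose $r\le r_0$, $\eta\le\eta_0$ and $Mr^\alpha\le\eta^2$. Let $\Lambda=\max\{N(2r),\eta^{-A_1}\}$. Apply Proposition 4.3 at scale $r$ with $\tau=(1+C'\eta)\Lambda$. For large $C'$ and small $\eta_0$, the term containing $E(4r)$ is at most $\frac12E(2r)$. Hence
$$N(r)\le(1+C\eta)\max\{N(2r),\eta^{-A_1}\}.\tag{5.2}$$
Taking $\eta=\eta_0$ gives in particular
$$N(r)\le C(1+N(2r)).\tag{5.3}$$

Now let $\beta=\min\{\alpha/2,1/(2A_2)\}$. If $r_0$ is small, we may take $\eta=r^{\beta/A_1}$ in (5.2). Along the radii $r_j=2^{-j}R$, the product of the factors $1+Cr_j^{\beta/A_1}$ is bounded. Moreover $N(r)\le N(r_{j+1})+N(r_j)$ for $r_{j+1}\le r\le r_j$. Therefore
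$$N(r)\le C\big(N(R)+r^{-\beta}\big)\qquad(0<r\le R\le r_0).\tag{5.4}$$

**Step 3: matching.** Put $\Lambda=1+N(R)$ and $\rho=\min\{R,\Lambda^{-1/\beta}\}$. Then $N(r)\le C\Lambda$ for $\rho\le r\le R$. This is trivial if $\rho=R$, and otherwise it follows from (5.4).

Fix a power of two $K\ge2C_1$. By (5.3), $\log_2\big(E(\rho)/E(\rho/K)\big)\le C\Lambda$. So we can choose $\tau$ as in Step 1 with
$$\tau\le C\Lambda,\qquad2^\tau E(\rho/K)\ge2E(\rho).$$
If $r_0$ is small, then $\tau\le C\rho^{-\beta}\le\rho^{-1/A_2}$, so (5.1) applies.

Our choices give $G(\rho/K)\ge2C_1^\tau G(\rho)$. Thus (5.1) with $s=\rho/K$ yields
$$G(\rho)\le G(r)\qquad\text{for all }r\le\rho/K.$$
Now (5.1) with $s=2r$ gives $G(2r)\le2C_1^\tau G(r)$. Hence $N(r)\le C\tau\le C\Lambda$ for $r\le\rho/K$. For $\rho/K\le r\le\rho$ we have $N(r)\le N(\rho)+\tau$. Theorem A is proved. ∎

**Proof of Corollary B.** Let $E_c$ denote the function $E$ for $(u,q-c)$. We allow any constant $c$ when $\kappa\equiv0$ and (Dir) or (Nav) holds, and only $c=0$ otherwise. Then $(u,q-c)$ is again an $M$-solution.

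Since $|c|R^{1+n/2}\le C(E_c(R)+E(R))$, we have, uniformly in $c$,
$$E_c(2R)/E_c(R)\le CE(2R)/\|u\|_{\Omega_R}.$$
The usual Caccioppoli inequality gives $E_c(r/2)\le C\|u\|_{\Omega_r}$ for an allowed $c=c(r)$. (In case (Rob) with $\kappa\equiv0$ no constant is needed, since test fields may have nonzero flux through $\Gamma$.) Apply Theorem A twice to pass from $E_c(r/2)$ to $E_c(2r)\ge\|u\|_{\Omega_{2r}}$. ∎

## 6. Proof of Theorem C

**(a)** We follow the $A_\infty$ strategy of [GL, AE]. Let $E_z$ denote $E$ centred at $z\in\Gamma\cap B_{r_0/2}$. Then $E_z(2r_0)/E_z(r_0)\le K^2$. By Theorem A, $E_z$ is doubling, uniformly in $z$. We claim that for all sufficiently small $r$,
$$E_z(r)\le Cr^{1/2}\|u\|_{\Gamma\cap B(z,r)}.\tag{6.1}$$

Suppose not. Rescaling gives $M_j$-solutions with
$$M_j\to0,\qquad E(1)=1,\qquad E(8)\le C,\qquad\|u_j\|_{\Gamma\cap B_1}\to0 .$$
Flatten them and pass to a subsequence. By Lemma 2.1, the weak limit has zero data in $B_4^+$. Both its trace and its traction vanish on $\partial H\cap B_1$. Its extension by zero across this disc is a solution, hence biharmonic, hence zero.

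Take $\chi\in C_c^\infty(B_4)$ equal to one on $B_2$, and consider the data of $(\chi\tilde u_j,\chi\tilde q_j)$. By (2.3) and Rellich's theorem, $F_j,g_j\to0$ in $L^2$. The $F_{0,j}$ are bounded in $L^2$ and tend weakly to zero by (2.1). They therefore tend to zero in $(H^1)^*$. Likewise $\chi\tilde q_j\to0$ in $H^{-1}$. Now (H2) with $\ell=0$ gives $E(1)\to0$, a contradiction. This proves (6.1).

Let $p=2n/(n-1)$. The trace Sobolev inequality, doubling and (6.1) give
$$\Big(r^{1-n}\int_{\Gamma\cap B(z,2r)}|u|^p\Big)^{1/p}\le Cr^{-n/2}E_z(4r)\le C\Big(r^{1-n}\int_{\Gamma\cap B(z,r)}|u|^2\Big)^{1/2}.$$
So $|u|^2$ is locally a doubling weight on $\Gamma$ that satisfies a reverse Hölder inequality. By the Coifman–Fefferman theorem [CF] it is a Muckenhoupt weight. That is, for some $s>0$, the means over $\Gamma\cap B_{r_1}$ satisfy
$$\operatorname{mean}|u|^2\cdot\big(\operatorname{mean}|u|^{-s}\big)^{2/s}\le C .$$
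The first factor is bounded below by (6.1) and doubling. This proves (a).

**(b)** Under these hypotheses, [BCD, Theorem 1.3] gives
$$\|u_1-u_2\|_{\mathcal O}+\|q_1-q_2\|_{\mathcal O}\le C|\log\varepsilon|^{-1/2}.$$
On $\Gamma_0$ we have $(a_2-a_1)u_1=S(u_1-u_2,q_1-q_2)\nu+a_2(u_1-u_2)$. Interpolating with the $H^2\times H^1$ bound and taking traces, we get
$$\|(a_1-a_2)u_1\|_{\Gamma_0}\le C|\log\varepsilon|^{-c}.$$

The field $u_1$ is bounded, so $(u_1,q_1)$ satisfies (1.1) and (Rob). Its norm on any interior ball of fixed radius is bounded below. Otherwise, iterating Corollary 4.4 would contradict $\|u_1\|_{\mathcal O}\ge1/M$. So part (a) applies near each point of $\mathcal K$, and $\int_{\mathcal K}|u_1|^{-s}\le C$.

Split $\mathcal K$ according to whether $|u_1|<t$. This gives
$$\|a_1-a_2\|_{\mathcal K}^2\le Ct^s+Ct^{-2}|\log\varepsilon|^{-2c}.$$
Take $t=|\log\varepsilon|^{-c/2}$. ∎

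## 7. Proof of Theorem D

We follow the scheme of [ABRV], in which a rough estimate is improved once the obstacles are known to be close. We work at a positive distance from both obstacles; a similar device appears in [W].

A *chain* is a sequence of small balls $B(x_j,r_j)$, $0\le j\le J$, such that $B(x_{j+1},r_{j+1})\subset B(x_j,2r_j)$ and each $B(x_j,4r_j)$ lies in the domain. For a solution of (1.1) of bounded norm, Corollary 4.4 gives
$$E_{x_J}(r_J)\le C\,E_{x_0}(r_0)^{\vartheta^J}.\tag{7.1}$$

A path at distance $t$ from the boundary can be replaced by a chain of at most $Ct^{-n}$ balls of radius $ct$. Also, the sets $\{x\in\mathcal O_i:\operatorname{dist}(x,\partial\mathcal O_i)>t\}$ are connected for $t\le c$ [ARRV, Proposition 5.5].

The difference of two solutions of the same model, both with bounded $U$, satisfies (1.1). Every infinitesimal rigid motion $a$ solves the interior equations of both models. In the fluid case its pressure is $b|a|^2/2+\text{const}$.

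**Step 1: lower bounds for the strain.** First,
$$\|e(u_i)\|_B\ge c_t>0\qquad\text{for every ball }B\subset\mathcal O_i\text{ of radius }t.\tag{7.2}$$
Indeed, by the inequalities of Korn and Nečas, $(u_i,q_i)$ differs in $B$ from a bounded rigid solution by at most $C_t\|e(u_i)\|_B$ in $H^1\times L^2$. By (7.1), this smallness propagates to all points at distance at least $t'$ from $\partial\mathcal O_i$. The remaining layer contributes $O(\sqrt{t'})$ to $\|e(u_i)\|$. Fix $t'$ small and use (1.3).

Next, there is $K$ such that
$$\|e(u_i)\|_{\mathcal O_i\cap B(z,r)}\ge cr^K\qquad(z\in\partial D_i,\ 0<r\le c).\tag{7.3}$$
Given $z$ and $r$, modify the solution as follows. In the fluid case, subtract from the pressure its mean on $\mathcal O_i\cap B(z,r)$. In the traction-free case, subtract the rigid motion given by Korn's inequality on this set. In the clamped case, do nothing.

The modified pair is uniformly bounded, and it satisfies (1.1) and the same boundary condition. By the inequalities of Korn, Poincaré and Nečas,
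$$E_z(r)\le Cr\|e(u_i)\|_{\mathcal O_i\cap B(z,r)}.$$
By (7.2), its doubling index at a fixed scale is bounded, and $E_z$ at that scale is bounded below. Theorem A gives $E_z(r)\ge cr^K$, and (7.3) follows.

**Step 2: the Cauchy data.** Let $(u,q)=(u_1-u_2,q_1-q_2)$, and let $B$ be a small fixed ball centred on $\Sigma$. Extend $u$ to $B\setminus\mathcal O$ by lifting its trace, with $H^1$ norm at most $C\varepsilon$ there. Extend $q$ by zero, and $\kappa$ by its value at the centre. Then in $B$,
$$\operatorname{div}S=1_{\mathcal O}f+\operatorname{div}F,\qquad\operatorname{div}u+\kappa q=g,\qquad\|(F,g)\|\le C\varepsilon .$$

By (H1), in a half-space containing $B$, we can remove $F$ and $g$ by subtracting a pair of norm at most $C\varepsilon$. The resulting pair is $O(\varepsilon)$ in $B\setminus\mathcal O$. It satisfies the hypotheses of Corollary 4.4 with $\|\psi\|\le C\varepsilon$.

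Apply that corollary to a ball in $B\setminus\mathcal O$ whose double reaches into $\mathcal O$. We obtain a fixed ball $B_*\Subset\mathcal O$, close to $\Sigma$, with
$$\|U\|_{B_*}\le C\varepsilon^\vartheta.\tag{7.4}$$

**Step 3: the energy in the hidden region.** Let $\delta(x)=\operatorname{dist}(x,D_1\cup D_2)$. For small $h$, let $G_h$ be the component of $\mathcal O\cap\{\delta>h\}$ adjacent to $\partial\mathcal O$. Put
$$T_h=G_h\cap\{\delta<2h\},\qquad s(h)=h^\alpha+\sup_{T_h}|U|.$$
Note that $|T_h|\le Ch$.

Define a Lipschitz function $\chi$ by $\chi=(2-\delta/h)_+$ on $G_h$ and $\chi=1$ elsewhere in $\mathcal O$. Test the equation for $u_i$ with $\chi u_i$. With $b=0$ in the solid case, this gives
$$\int_{\mathcal O_i}\chi\,\sigma_i:\nabla u_i=\int_{T_h}\Big(\frac b2|u_i|^2u_i\cdot\nabla\chi-(\sigma_i\nabla\chi)\cdot u_i\Big).$$

At almost every $x\in T_h$, the vector $\nabla\delta(x)$ is the normal to $\partial D_j$ at a nearest point, for $j=1$ or $2$. Use the boundary condition for $u_j$ at that point, together with (1.3). Under the Dirichlet condition we get $|u_i(x)|\le Cs(h)$. Under the traction condition we get $|\sigma_i\nabla\delta(x)|\le Cs(h)$. Since $|\nabla\chi|\le1/h$, in all cases
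$$\|e(u_i)\|^2_{\mathcal O_i\setminus G_h}\le Cs(h)\qquad(i=1,2).\tag{7.5}$$

**Step 4: from energy to distance.** Let $\mathsf d$ be the sum of the two Hausdorff distances. We claim that
$$\mathsf d\le Cs(h)^{1/(2K)}.\tag{7.6}$$
We may assume $s(h)$ is small. Let $\rho=C's(h)^{1/(2K)}$ with $C'$ large. By (7.3) and (7.5), every ball of radius $\rho$ centred on $\partial D_1\cup\partial D_2$ meets $G_h\subset\mathcal O_1\cap\mathcal O_2$. In particular, $\partial D_2$ does not meet
$$D_1^\rho=\{x\in D_1:\operatorname{dist}(x,\partial D_1)>\rho\}.$$

Let $x\in\overline{D_1}$. Moving inward along the normal, we find a connected subset of $D_1^\rho$ that comes within $C\rho$ of $x$ and contains a ball of fixed radius. This connected set lies either in $D_2$ or in $\mathcal O_2$. In the second case the ball lies in $\mathcal O_2\setminus G_h$, contrary to (7.2) and (7.5). So $\operatorname{dist}(x,D_2)\le C\rho$.

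If $x\in\partial D_1$, then $x$ is also within $\rho$ of $\mathcal O_2$. It is therefore within $C\rho$ of $\partial D_2$. Exchanging the indices proves (7.6).

**Step 5: the logarithmic rate.** Suppose that, for every $x\in T_h$, the ball $B(x,ch)$ is reached from $B_*$ by a chain of length at most $J$ in $\mathcal O_1\cap\mathcal O_2$. By (7.1), (7.4) and the Hölder bound on $U$,
$$s(h)\le C\big(h^\alpha+h^{-1-n/2}\varepsilon^{\vartheta^{J+1}}\big).\tag{7.7}$$
By the definition of $G_h$ we can always take $J\le Ch^{-n}$. Choosing first $h$ and then $\varepsilon$ small, (7.6) shows that $\mathsf d\to0$ uniformly as $\varepsilon\to0$.

So we may assume that $\mathsf d$ and $h$ are below a small constant $d_0$. Let $x\in T_h$. Let $z_i\in\partial D_i$ be nearest points to $x$, with normals $\nu_i$ pointing out of $D_i$. Both points are within $3d_0$ of $x$.

We have $|\nu_1-\nu_2|\le\frac12$. Otherwise, for a small fixed $t$, the point $z_1+t(\nu_2-\nu_1)$ would lie in $D_1$ at distance at least $ct-Cd_0>\mathsf d$ from $D_2$. Consequently, for a fixed $t_0>0$,
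$$\delta(x+t\nu_1)\ge c(h+t)\qquad(0\le t\le t_0).$$
This segment carries a chain of $C\log(1/h)$ balls with geometrically varying radii.

Its endpoint $x+t_0\nu_1$ is joined to $B_*$ by a path at a fixed distance from $\partial\mathcal O_1$. For small $d_0$, this path is also at a fixed distance from $D_2$. Hence $J\le C\log(1/h)$, and so $\vartheta^{J+1}\ge h^{C_2}$ for some $C_2$.

Take $h=|\log\varepsilon|^{-1/(2C_2)}$. Then $\varepsilon^{\vartheta^{J+1}}\le e^{-|\log\varepsilon|^{1/2}}$, and (7.7) gives $s(h)\le Ch^\alpha$. By (7.6), $\mathsf d\le C|\log\varepsilon|^{-c}$.

**Step 6: optimality.** We use the entropy argument of Mandache [Ma] and Di Cristo–Rondi [DR]. Take the Stokes system or a constant-coefficient Lamé system, with $\mathcal O=B_1$ and $\Sigma=\partial B_1$. Prescribe $u=(x_2,x_1,0,\dots,0)$ on $\partial B_1$.

On $\partial B_{1/4}$ choose $ct^{-(n-1)/2}$ disjoint caps of radius $\sqrt t$. On each cap, either place a smooth bump of height $t$ or do not. This gives $\exp(ct^{-(n-1)/2})$ uniformly $C^2$ obstacles, at mutual Hausdorff distance at least $ct$.

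In the fluid case, normalize the pressure to have mean zero on $\{3/4<|x|<1\}$. By elliptic regularity and Korn's inequality, all these solutions satisfy (1.3) with one $M$.

The solutions are bounded and biharmonic in $\{1/2<|x|<1\}$. Their traces on $\partial B_{3/4}$ are therefore approximated within $\varepsilon$ in $H^{1/2}$ by spherical harmonics of degree at most $C|\log\varepsilon|$. So the traces have an $\varepsilon$-net with at most $\exp(C|\log\varepsilon|^n)$ elements.

Take $\varepsilon=\exp(-ct^{-(n-1)/(2n)})$ with $c$ small. By the pigeonhole principle, two of the traces are within $2\varepsilon$ of each other. By the energy estimate in $\{3/4<|x|<1\}$, the corresponding tractions differ by at most $C\varepsilon$ in $H^{-1/2}(\partial B_1)$. The two obstacles are at distance at least $c|\log\varepsilon|^{-2n/(n-1)}$. ∎
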